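\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{choice}[theorem]{Choice}
\newtheorem{context}[theorem]{Context}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gr}{\mathfrak r}
\newcommand{\gu}{\mathfrak u}
\newcommand{\gG}{\mathfrak g}
\newcommand{\gf}{\mathfrak g_f}
\newcommand{\sF}{\mathscr F}
\newcommand{\cC}{\mathcal C}
\newcommand{\nx}{\operatorname{nx}}
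\newcommand{\rest}{{\restriction}}
\newenvironment{PROOF}[1]
 {\begin{proof}\renewcommand{\qedsymbol}{$\square_{\text{#1}}$}}{\end{proof}}

\begin{document}

\title{Filter dichotomy, oracles and the size of the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that if the reaping number $\gr$ is at least $\aleph_3$, then the groupwise density number, even in its version for ideals, is at most $\gr$. Consequently $\gu<\gG$ and the filter dichotomy each imply $2^{\aleph_0}\le\aleph_3$. In a c.c.c.\ extension of a model of GCH they imply $2^{\aleph_0}=\aleph_2$. Whether the value $\aleph_3$ can occur in other models is left open. The proof finds a two-dimensional $(\lambda,\lambda^+)$ scheme resembling that of Shelah's ``Large continuum, oracles'' inside a given universe, instead of using it to force.
\end{abstract}

\maketitle
\setcounter{section}{-1}

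\section{Introduction}

Suppose that the reaping number $\lambda$ is smaller than the groupwise density number. From this we build an array of reals of height $\lambda$ and width $\lambda^+$, and we show that no such array exists when $\lambda\ge\aleph_3$. Hence $\gu<\gG$ bounds the continuum $\gc$, and so does the filter dichotomy FD. The definitions are recalled in \S2.

Blass and Laflamme \cite{BL} proved that $\gu<\gG$ is consistent and implies FD. The inequality holds in the Blass--Shelah, Miller and Matet models, see \cite{Bl10}. All of these have $\gu=\aleph_1$ and $\gc=\aleph_2$. In general, $\gu<\gG$ implies $\gb=\gu$ and $\gG=\gc$ by \cite{Bl90}, and $\gG\le\gb^+$ by \cite{Sh887}. So the only possible pattern is
\[
\gb=\gu=\lambda,\qquad \gG=\gc=\lambda^+ .
\]
To our knowledge no model with $\lambda>\aleph_1$ has been found, and no bound on $\lambda$ has been proved.

This is just the pattern for which the forcing of \cite{Sh895} was designed. Thesis 0.1 of that paper proposes that results about the pair $\aleph_1,\aleph_2$ carry over to $\lambda,\lambda^+$. Its test problems do not include the following one.

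\begin{problem}\label{prob}
\leavevmode
\begin{enumerate}
\item[(A)] Is $\gu<\gG$, or at least FD, consistent with arbitrarily large continuum?
\item[(B)] Can it be obtained together with $\gc>\aleph_2$ by c.c.c.\ forcing over a model of GCH, or by the forcing of \cite{Sh895}?
\end{enumerate}
\end{problem}

Both answers are negative. We prove a general theorem on oracles in \S1. The answer to (A) is stated in \S2 and proved in \S3 and \S4. Part (B) is treated in \S5.

\begin{discussion}
1) From \cite{Sh895} we take the words ``vertical'', ``horizontal'' and ``oracle'', and the two layouts are similar. A vertical object of size $\lambda$ is fixed in advance. Then come $\lambda^+$ horizontal steps, each meeting $\lambda$ demands, and the two directions are tied together by a game. There the fixed object includes winning strategies, which keep a forcing construction going. Here it includes winning plays, which keep an induction going in ZFC. We use none of the forcing theorems of that paper.

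\noindent
2) The closest earlier result is Shelah's inequality $\gG\le\gb^+$ \cite{Sh887}. We use it, and Claims \ref{ad} and \ref{sep} are in the spirit of its proof. Claim \ref{exist} is an instance of his club guessing argument.

\noindent
3) Raisonnier's rapid filter \cite{Ra} and Todorcevic's selective ultrafilter from $\mathrm{MA}_{\aleph_1}$ (see \cite{BMS}) are both read off objects of size $\aleph_1$, and neither can exist under FD. These examples suggested our use of Todorcevic's function $\rho$.

\noindent
4) Both cardinals in the hypothesis matter. By \cite{BS}, $\gu<\gd$ is consistent with arbitrarily large values. By \cite{MS}, $\aleph_2\le\gb<\gG$ can be obtained by c.c.c.\ forcing.
\end{discussion}

One case remains, and we do not settle it. Section 5 gives restrictions on a possible model.

\begin{question}\label{open}
Is FD, or $\gu<\gG$, consistent with $\gc=\aleph_3$?
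\end{question}

\begin{definition}
1) $\sF$ is the set of nondecreasing $f\colon\omega\to\omega$ with $f(t)>t$ for all $t$. Intervals are intervals of natural numbers. ``Almost all'', $\subseteq^*$ and $\le^*$ allow finitely many exceptions.

\noindent
2) For infinite $x\subseteq\omega$, let $\nx_x(t)$ be the least member of $x$ above $t$. So $\nx_x\in\sF$.

\noindent
3) For $x\subseteq\omega$ and $f\in\sF$ let
\[
N_f(x)=\{t<\omega: x\cap(t,f(t)]\ne\emptyset\}.
\]
The operation $N_f$ commutes with unions and sends finite sets to finite sets. If $f\le^* f'$ then $N_f(x)\subseteq^* N_{f'}(x)$.
\end{definition}

\section{The oracle theorem}

Three kinds of objects appear in this section.
\begin{enumerate}
\item[(a)] A \emph{reaping scale} is the vertical direction. It is a sequence of $\lambda$ functions which measure the length of intervals, in such a way that no set has long runs together with its complement.
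\item[(b)] A \emph{stack} is one horizontal step. It has $\omega_1$ levels, and at each time each level supplies two adjacent intervals.
\item[(c)] An \emph{oracle} is a list of $\lambda$ plays of length $\omega_1$, fixed before any stack is given.
\end{enumerate}
We want to show that the two intervals of a level are seldom both long. If the pairs of intervals are disjoint, this follows from (a). To make them disjoint we argue by induction on $\omega_1$, and each stage may need a higher member of the scale. At a limit stage the diagonal maximum of the members used so far has to be bounded by the scale. The oracle lets us arrange this beforehand.

\begin{context}\label{rho}
$\lambda$ is a regular uncountable cardinal. We fix a function $\rho\colon[\omega_1]^2\to\omega$ with the following properties, see \cite[Chapter 3]{To}. For $\alpha<\beta<\eta<\omega_1$:
\begin{enumerate}
\item[(a)] $\rho(\cdot,\eta)$ is finite-to-one on $\eta$;
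\item[(b)] $\rho(\alpha,\eta)\le\max\{\rho(\alpha,\beta),\rho(\beta,\eta)\}$;
\item[(c)] $\rho(\alpha,\beta)\le\max\{\rho(\alpha,\eta),\rho(\beta,\eta)\}$.
\end{enumerate}
\end{context}

\begin{definition}
Let $\lambda>\aleph_1$. A \emph{$\lambda$-oracle} is a set $\cC$ of at most $\lambda$ functions from $\omega_1$ to $\lambda$ such that for every $F\colon{}^{<\omega_1}\lambda\to\lambda$ some $c\in\cC$ satisfies
\[
c(\eta)\ge F(c\rest\eta)\quad\text{for all }\eta<\omega_1 .
\]
\end{definition}

Think of a game of length $\omega_1$ in which one player names ordinals below $\lambda$ and the other has to match or exceed them. An oracle contains a successful play against every strategy of the first player. It is a guessing principle, and not an oracle in the sense of the oracle chain condition.

\begin{observation}\label{easy}
Let $\lambda>\aleph_1$.

\noindent
1) If $\lambda^{\aleph_1}=\lambda$ then there is a $\lambda$-oracle.

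\noindent
2) A $\lambda$-oracle remains one after any $\lambda$-c.c.\ forcing which preserves $\aleph_1$.
\end{observation}

\begin{PROOF}{\ref{easy}}
1) Take all functions from $\omega_1$ to $\lambda$.

\noindent
2) Let $\dot F$ name a function from ${}^{<\omega_1}\lambda$ to $\lambda$. For each countable sequence $s$ of the ground model, the chain condition gives $F'(s)<\lambda$ which is forced to bound $\dot F(s)$. A member of the oracle which works for $F'$ works for $\dot F$.
\end{PROOF}

We use the following theorem of Shelah on the ideal $I[\lambda]$, see \cite[\S1]{Sh420} or \cite[\S3]{Ei}.

\begin{fact}\label{app}
If $\lambda\ge\aleph_3$ is regular, then there are countable sets $a_\beta\subseteq\lambda$ for $\beta<\lambda$, and a stationary $S\subseteq\{\delta<\lambda:\operatorname{cf}(\delta)=\aleph_1\}$, with the following property. Every $\delta\in S$ has an unbounded subset $A_\delta$ of order type $\omega_1$ such that $A_\delta\cap\sigma\in\{a_\beta:\beta<\delta\}$ for all $\sigma<\delta$.
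\end{fact}

\begin{claim}\label{exist}
If $\lambda\ge\aleph_3$ then there is a $\lambda$-oracle.
\end{claim}

\begin{PROOF}{\ref{exist}}
Fix the objects of \ref{app}. All clubs of $\lambda$ below contain $0$. For a club $E$ and $\alpha<\lambda$ let $d_E(\alpha)=\max(E\cap(\alpha+1))$.

Let $\delta\in S$ be a limit point of $E$. By recursion on $\eta<\omega_1$ define:
\begin{itemize}
\item $\sigma_\eta=\sup\{\alpha_\zeta+1:\zeta<\eta\}$;
\item $\beta_\eta$, the least $\beta$ with $a_\beta=A_\delta\cap\sigma_\eta$;
\item $\alpha_\eta$, the least $\alpha\in A_\delta\setminus\sigma_\eta$ with $d_E(\alpha)>\beta_\eta$.
\end{itemize}
These ordinals exist and are below $\delta$. Put $c_{\delta,E}(\eta)=d_E(\alpha_\eta)$, and let $\cC_E$ be the set of all these functions $c_{\delta,E}$.

For $\beta<\lambda$, run the same recursion with $a_\beta$ in place of $A_\delta$ for as long as possible. Let $s_E(\beta)$ be the resulting countable sequence of values $d_E(\alpha_\zeta)$. The first $\eta$ steps of the recursion for $\delta$ refer only to $A_\delta\cap\sigma_\eta$. Therefore
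\[
c_{\delta,E}\rest\eta=s_E(\beta_\eta).
\]

Suppose that no $\cC_E$ is an oracle, and let $F_E$ witness this. The set
\[
E'=\{\gamma\in E: F_E(s_E(\beta))<\gamma\text{ for all }\beta<\gamma\}
\]
is a club. Define $E_i$ for $i\le\omega_2$ by $E_0=\lambda$ and $E_{i+1}=E_i'$, taking intersections at limits. These are clubs because $\lambda>\aleph_2$. Choose $\delta\in S$ which is a limit point of $E_{\omega_2}$.

For each $\alpha\in A_\delta$ the sequence $\langle d_{E_i}(\alpha):i<\omega_2\rangle$ is nonincreasing, hence eventually constant. As $|A_\delta|=\aleph_1$, there is $i<\omega_2$ such that $d_{E_i}$ and $d_{E_{i+1}}$ agree on $A_\delta$. Let $c=c_{\delta,E_i}$. For every $\eta$ we have $c(\eta)\in E_i'$ and $c(\eta)>\beta_\eta$. So
\[
c(\eta)>F_{E_i}(s_{E_i}(\beta_\eta))=F_{E_i}(c\rest\eta),
\]
contrary to the choice of $F_{E_i}$.
\end{PROOF}

Next comes the vertical direction. Recall that $\gb$ is the least size of a $\le^*$-unbounded subset of ${}^\omega\omega$. The reaping number $\gr$ is the least size of a family $\mathcal R$ of infinite subsets of $\omega$ such that for every $A\subseteq\omega$ some $R\in\mathcal R$ satisfies $R\subseteq^*A$ or $R\subseteq^*\omega\setminus A$.

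\begin{definition}
1) A \emph{reaping scale} is a $\le^*$-increasing sequence $\bar h=\langle h_\gamma:\gamma<\lambda\rangle$ in $\sF$ such that for every $A\subseteq\omega$ there is $\gamma$ for which $N_{h_\gamma}(A)$ or $N_{h_\gamma}(\omega\setminus A)$ is cofinite. It need not be dominating.

\noindent
2) A function $f\in\sF$ is \emph{tame} if $f\le^*h_\gamma$ for some $\gamma<\lambda$.

\noindent
3) For $\eta<\omega_1$ and $s\colon\eta\to\lambda$ define $k_s\in\sF$ by
\[
k_s(t)=\max\bigl(\{t+1\}\cup\{h_{s(\beta)}(t):\beta<\eta,\ \rho(\beta,\eta)\le t\}\bigr).
\]
4) For $\cC\subseteq{}^{\omega_1}\lambda$, we say that $\bar h$ is \emph{closed for} $\cC$ if $k_{c\rest\eta}$ is tame whenever $c\in\cC$ and $\eta<\omega_1$.
\end{definition}

\begin{claim}\label{scale}
1) If $\lambda=\gb=\gr$, $\cC\subseteq{}^{\omega_1}\lambda$ and $|\cC|\le\lambda$, then there is a reaping scale closed for $\cC$.

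\noindent
2) Let $\bar h$ be a reaping scale. Any fewer than $\lambda$ tame functions are $\le^*$-bounded by a single $h_\gamma$. For every $v\in{}^\omega\omega$ there is $\gamma$ such that $h_\gamma(t)\ge v(t)$ for infinitely many $t$.
\end{claim}

\begin{PROOF}{\ref{scale}}
1) Let $\{R_\gamma:\gamma<\lambda\}$ witness $\gr=\lambda$. Let $\langle s_\gamma:\gamma<\lambda\rangle$ list the empty sequence and all proper initial segments of members of $\cC$. Using $\gb=\lambda$, choose $h_\gamma\in\sF$ recursively so that it eventually dominates
\begin{itemize}
\item $h_{\gamma'}$ for all $\gamma'<\gamma$;
\item $\nx_{R_\gamma}$;
\item $k_{s_{\gamma'}}$ for all $\gamma'<\gamma$ such that the range of $s_{\gamma'}$ is contained in $\gamma$.
\end{itemize}
If $R_\gamma\subseteq^*B$ then $N_{h_\gamma}(B)$ is cofinite, so $\bar h$ is a reaping scale. It is closed for $\cC$ because countable subsets of $\lambda$ are bounded.

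\noindent
2) The first assertion holds as $\lambda$ is regular. Suppose the second fails for $v$; we may assume $v\in\sF$. Let $m_0=0$ and $m_{j+1}=v(m_j)$, and let $A$ be the union of the intervals $(m_j,m_{j+1}]$ with $j$ even. For every $\gamma$ and almost all $j$ we have $h_\gamma(m_j)\le m_{j+1}$. So $N_{h_\gamma}(A)$ omits $m_j$ for almost all odd $j$, and $N_{h_\gamma}(\omega\setminus A)$ omits $m_j$ for almost all even $j$. This is a contradiction.
\end{PROOF}

We turn to the horizontal steps.

\begin{definition}\label{stack}
1) A \emph{stack} is a family $\mathbf g=\langle g^\ell_\beta:\beta<\omega_1,\ \ell\le2\rangle$ of members of $\sF$ such that
\begin{enumerate}
\item[(a)] $g^0_\beta\le g^1_\beta\le g^2_\beta$ everywhere;
\item[(b)] $g^2_\alpha(t)\le g^0_\beta(t)$ whenever $\alpha<\beta$ and $\rho(\alpha,\beta)\le t$.
\end{enumerate}
2) For $h\in\sF$, we say that $\beta$ is \emph{$h$-wide at $t$} (in $\mathbf g$) if
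\[
h(g^0_\beta(t))\le g^1_\beta(t)\quad\text{and}\quad h(g^1_\beta(t))\le g^2_\beta(t).
\]
3) For $\eta<\omega_1$, $h\in\sF$ and a function $\tau$ into $\omega$ whose domain includes $\eta$, let
\[
X_{\mathbf g}(\eta,h,\tau)=\{\beta<\eta:\rho(\beta,\eta)\ge\tau(\beta)\text{ and $\beta$ is $h$-wide at }\rho(\beta,\eta)\}.
\]
\end{definition}

\begin{remark}\label{mono}
Suppose $h(m)\le h'(m)$ for all $m\ge t_0$. Since $g^\ell_\beta(t)>t$, a level which is $h'$-wide at some $t\ge t_0$ is also $h$-wide at $t$. By \ref{rho}(a), it follows that $h\le^*h'$ implies $X_{\mathbf g}(\eta,h',\tau)\subseteq^*X_{\mathbf g}(\eta,h,\tau)$.
\end{remark}

The next claim treats the case in which the intervals are already disjoint.

\begin{claim}\label{two}
Let $\bar h$ be a reaping scale and $\mathbf g$ a stack. Let $X\subseteq\omega_1$, and let $\beta\mapsto t_\beta$ be a finite-to-one map from $X$ to $\omega$ such that
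\[
\max\{t_\alpha,\rho(\alpha,\beta)\}\le t_\beta\quad\text{for all $\alpha<\beta$ in $X$.}
\]
Then for some $\gamma<\lambda$, only finitely many $\beta\in X$ are $h_\gamma$-wide at $t_\beta$.
\end{claim}

\begin{PROOF}{\ref{two}}
For $\alpha<\beta$ in $X$ we have $g^2_\alpha(t_\alpha)\le g^2_\alpha(t_\beta)\le g^0_\beta(t_\beta)$. So the intervals
\[
I^\ell_\beta=\bigl(g^\ell_\beta(t_\beta),\,g^{\ell+1}_\beta(t_\beta)\bigr]\qquad(\beta\in X,\ \ell<2)
\]
are pairwise disjoint. Let $A=\bigcup_{\beta\in X}I^0_\beta$. Choose $\gamma$ such that $N_{h_\gamma}(A)$ or $N_{h_\gamma}(\omega\setminus A)$ is cofinite.

Suppose $\beta\in X$ is $h_\gamma$-wide at $t_\beta$. As $I^0_\beta\subseteq A$, we get $g^0_\beta(t_\beta)\notin N_{h_\gamma}(\omega\setminus A)$. As $I^1_\beta\cap A=\emptyset$, we get $g^1_\beta(t_\beta)\notin N_{h_\gamma}(A)$. Both numbers exceed $t_\beta$. So the times $t_\beta$ of such $\beta$ are bounded, and there are only finitely many such $\beta$.
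\end{PROOF}

\begin{theorem}\label{oracle}
Assume $\lambda>\aleph_1$, $\cC$ is a $\lambda$-oracle and $\bar h$ is a reaping scale closed for $\cC$. Then for every stack $\mathbf g$ there are a tame $h$ and $\tau\colon\omega_1\to\omega$ such that $X_{\mathbf g}(\eta,h,\tau)$ is finite for every $\eta<\omega_1$.
\end{theorem}

\begin{PROOF}{\ref{oracle}}
We omit the subscript $\mathbf g$. Let $\eta\le\omega_1$. Call $s\colon\eta\to\lambda$ \emph{good} if there is $\tau_s\colon\eta\to\omega$ such that for every $\beta<\eta$:
\begin{enumerate}
\item[$(*)_1$] the set $X(\beta,h_{s(\beta)},\tau_s)$ is finite, and $\tau_s(\beta)$ is the least natural number which exceeds $\rho(\alpha,\beta)$ for all $\alpha$ in this set.
\end{enumerate}
The set in $(*)_1$ depends only on $s(\beta)$ and $\tau_s\rest\beta$. Hence $\tau_s$ is unique, and initial segments of $s$ are good with the corresponding restrictions of $\tau_s$. A sequence of limit length is good if all its proper initial segments are.

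The main point is the following.
\begin{enumerate}
\item[$(*)_2$] If $\eta<\omega_1$, $s\colon\eta\to\lambda$ is good and $k_s$ is tame, then there is $F(s)<\lambda$ such that $X(\eta,h_\gamma,\tau_s)$ is finite for all $\gamma\in[F(s),\lambda)$.
\end{enumerate}
To prove it, let $X=X(\eta,k_s,\tau_s)$ and $t_\beta=\rho(\beta,\eta)$. We check the hypothesis of \ref{two}. Let $\alpha<\beta$ be in $X$.

Suppose $t_\alpha>t_\beta$. Then \ref{rho}(b),(c) give $\rho(\alpha,\beta)=t_\alpha$. By the definition of $k_s$ we have $k_s(m)\ge h_{s(\beta)}(m)$ for all $m\ge t_\beta$. Since $\alpha$ is $k_s$-wide at $t_\alpha$, it is $h_{s(\beta)}$-wide at $t_\alpha$ by \ref{mono}. Also $t_\alpha\ge\tau_s(\alpha)$, as $\alpha\in X$. So $\alpha\in X(\beta,h_{s(\beta)},\tau_s)$. Now $(*)_1$ and $\beta\in X$ give
\[
t_\alpha=\rho(\alpha,\beta)<\tau_s(\beta)\le t_\beta ,
\]
a contradiction. Thus $t_\alpha\le t_\beta$, and then $\rho(\alpha,\beta)\le t_\beta$ by \ref{rho}(c).

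By \ref{two} there is $\gamma_0$ such that $X\cap X(\eta,h_{\gamma_0},\tau_s)$ is finite. Choose $F(s)\ge\gamma_0$ with $k_s\le^*h_{F(s)}$. For $\gamma\ge F(s)$, the set $X(\eta,h_\gamma,\tau_s)$ is almost contained in this finite intersection, by \ref{mono}. This proves $(*)_2$.

Put $F(s)=0$ for all other $s\in{}^{<\omega_1}\lambda$. Choose $c\in\cC$ with $c(\eta)\ge F(c\rest\eta)$ for all $\eta<\omega_1$. Each $k_{c\rest\eta}$ is tame, because $\bar h$ is closed for $\cC$. So by $(*)_2$, if $c\rest\eta$ is good then $c\rest(\eta+1)$ is good. By induction $c$ is good.

As $\lambda>\aleph_1$ is regular, some $\delta<\lambda$ bounds the range of $c$. By $(*)_1$ and \ref{mono}, $h=h_\delta$ and $\tau=\tau_c$ are as required.
\end{PROOF}

\section{$\gu<\gG$ does not allow arbitrarily large continuum}

We follow \cite{Bl10} for cardinal characteristics. Filters contain all cofinite sets. Ideals contain all finite sets, and it is harmless to count $\mathcal P(\omega)$ as an ideal.

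\begin{definition}
1) A family $\mathcal G\subseteq\mathcal P(\omega)$ is \emph{groupwise dense} if it is closed under almost subsets and, for every partition of $\omega$ into finite intervals, the union of some infinitely many of the intervals belongs to $\mathcal G$.

\noindent
2) $\gG$ is the least number of groupwise dense families with no infinite set in common. $\gf$ is the least number of groupwise dense ideals with no infinite set in common.

\noindent
3) $\gu$ is the least size of a base for an ultrafilter on $\omega$.

\noindent
4) FD says that every filter on $\omega$ is mapped by some finite-to-one function onto an ultrafilter or onto the cofinite filter.
\end{definition}

We need the following known results; $\gh$ is the distributivity number of $\mathcal P(\omega)/\mathrm{fin}$.

\begin{fact}\label{known}
1) $\aleph_1\le\gh\le\gb\le\gr\le\gu$, the cardinal $\gb$ is regular, and $\gG\le\gf\le\gc$. See \cite{Bl10}, \cite{Mi}.

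\noindent
2) $\gf\le\gb^+$. See \cite{Sh887}.

\noindent
3) FD is equivalent to $\gu<\gf$. See \cite{Mi}, which builds on \cite{BL} and \cite{Bl90}.

\noindent
4) There are almost disjoint families $\mathcal B_\varepsilon$ of infinite subsets of $\omega$, for $\varepsilon<\gh$, such that every infinite subset of $\omega$ almost contains a member of some $\mathcal B_\varepsilon$. This is the base matrix theorem \cite{BPS}.
\end{fact}

\begin{theorem}\label{main}
Assume $\gr<\gf$. Then:
\begin{enumerate}
\item[(a)] $\gb=\gr$ and $\gc=\gr^+$;
\item[(b)] if $\gr>\aleph_1$, there is no $\gr$-oracle;
\item[(c)] $\gr\le\aleph_2$ and $\gc\le\aleph_3$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof is in \S4. Clause (a) is essentially known from \cite{Bl90}, \cite{Mi} and \cite{Sh887}; we include a short argument for completeness. The new clauses are (b) and (c).
\end{remark}

The theorem answers Problem \ref{prob}(A).

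\begin{corollary}\label{cor}
1) Each of $\gu<\gG$ and FD implies $\gc\le\aleph_3$.

\noindent
2) In ZFC, $\gG\le\gf\le\max\{\gr,\aleph_3\}$.
\end{corollary}

\begin{PROOF}{\ref{cor}}
By \ref{known}(1),(3), each hypothesis in part (1) implies $\gr<\gf$. Whenever $\gr<\gf$, we have $\gf\le\gc\le\aleph_3$ by \ref{main}(c).
\end{PROOF}

\section{Some specific ideals}

\begin{context}
In this section $\lambda=\gb<\gf$, and $\bar h=\langle h_\gamma:\gamma<\lambda\rangle$ is a reaping scale. In particular $\lambda<\gc$.
\end{context}

\begin{definition}
For $u\in\sF$, let $\mathcal I_u$ be the set of $y\subseteq\omega$ such that for some tame $f$,
\[
y\cap(t,u(t)]\subseteq(t,f(t)]\quad\text{for almost all }t.
\]
\end{definition}

\begin{claim}\label{ideals}
1) $\mathcal I_u$ is a groupwise dense ideal.

\noindent
2) If $\mathcal J$ is a groupwise dense ideal and $f\in\sF$, then $\{y:N_f(y)\in\mathcal J\}$ is a groupwise dense ideal.

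\noindent
3) Given $\lambda$ groupwise dense ideals and an infinite $z\subseteq\omega$, some infinite $x\subseteq z$ belongs to all of them.
\end{claim}

\begin{PROOF}{\ref{ideals}}
1) It is an ideal because the maximum of two tame functions is tame. Given an interval partition, let $I(t)$ be its first interval lying entirely above $u(t)$. By \ref{scale}(2) there are a tame $f$ and an infinite $T$ such that $f(t)\ge\max I(t)$ for $t\in T$. Let $y=\bigcup_{t\in T}I(t)$, a union of infinitely many intervals of the partition.

Suppose $t\in T$, $b\in I(t)$ and $b\le u(t')$. Then $u(t')>u(t)$, so $t'>t$ and $b\le f(t)\le f(t')$. Hence $y\in\mathcal I_u$.

\noindent
2) It is clearly an ideal. Let $\langle I_n:n<\omega\rangle$ be an interval partition. The sets $N_f(I_n)$ are finite, and each $t$ belongs to only finitely many of them. So there are an interval partition $\langle J_j:j<\omega\rangle$ and $n_0<n_1<\cdots$ with $N_f(I_{n_j})\subseteq J_j$. Choose an infinite $K$ with $\bigcup_{j\in K}J_j\in\mathcal J$. Then $y=\bigcup_{j\in K}I_{n_j}$ satisfies $N_f(y)\in\mathcal J$.

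\noindent
3) Let $e\colon\omega\to z$ be the increasing enumeration. The images under $e$ of the intervals of a partition lie in the successive intervals of another partition. So if $\mathcal J$ is a groupwise dense ideal, then so is $\{y:e[y]\in\mathcal J\}$. As $\lambda<\gf$, some infinite $y$ belongs to all these preimages. Let $x=e[y]$.
\end{PROOF}

The next claim produces intervals which are long at all times not close to $z$.

\begin{claim}\label{step}
For every infinite $z\subseteq\omega$ and $g\in\sF$ there is $g'\in\sF$ with $g\le g'$ and the following property. For every tame $h$ there is a tame $f$ such that
\[
h(g(t))\le g'(t)\quad\text{for almost all }t\in\omega\setminus N_f(z).
\]
\end{claim}

\begin{PROOF}{\ref{step}}
By \ref{ideals}(1),(3), choose an infinite $x\subseteq z$ which belongs to $\mathcal I_{h_\gamma\circ g}$ for every $\gamma<\lambda$. Let $g'=\max\{g,\nx_x\}$.

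Given $h\le^*h_\gamma$, let $f$ witness $x\in\mathcal I_{h_\gamma\circ g}$. Suppose $t$ is large enough and $g'(t)<h(g(t))$. Then $\nx_x(t)\in x\cap(t,h_\gamma(g(t))]$, so $\nx_x(t)\le f(t)$. As $x\subseteq z$, this gives $t\in N_f(z)$.
\end{PROOF}

We now look for many sets $z$ which are far from each other.

\begin{claim}\label{ad}
There are almost disjoint families $\mathcal A_i$ for $i<\lambda$ with the following property. For every interval partition there are $\gc$ pairs $(i,A)$ such that $A\in\mathcal A_i$ and $A$ includes infinitely many intervals of the partition.
\end{claim}

\begin{PROOF}{\ref{ad}}
For $\gamma<\lambda$ let $m^\gamma_0=0$, $m^\gamma_{n+1}=h_\gamma(m^\gamma_n)$ and $P^\gamma_n=[m^\gamma_n,m^\gamma_{n+1})$. With $\mathcal B_\varepsilon$ as in \ref{known}(4), let
\[
\mathcal A_{\gamma,\varepsilon}=\Bigl\{\bigcup_{n\in a}P^\gamma_n: a\in\mathcal B_\varepsilon\Bigr\}.
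\]
These are almost disjoint families. As $\gh\le\lambda$, we can index them by $\lambda$.

Given an interval partition, choose $v\in\sF$ such that every $[t,v(t))$ includes one of its intervals. By \ref{scale}(2), choose $\gamma$ with $h_\gamma(t)\ge v(v(t))$ for infinitely many $t$. If such a $t$ lies in $P^\gamma_n$, then $m^\gamma_{n+2}\ge h_\gamma(t)\ge v(v(t))$. Hence either $[t,v(t))\subseteq P^\gamma_n$ or $[v(t),v(v(t)))\subseteq P^\gamma_{n+1}$. So the set $Z$ of those $n$ for which $P^\gamma_n$ includes an interval of the partition is infinite.

There are $\gc$ almost disjoint infinite subsets of $Z$, and each almost contains a member of some $\mathcal B_\varepsilon$. These members are distinct, and they give the required pairs.
\end{PROOF}

\begin{claim}\label{sep}
There are infinite sets $z_\nu\subseteq\omega$ for $\nu<\gc$ with the following property. If $\gamma<\lambda$, $W\subseteq\gc$ and $|W|=\lambda^+$, then $\bigcap_{\nu\in w}N_{h_\gamma}(z_\nu)$ is finite for some finite nonempty $w\subseteq W$.
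\end{claim}

\begin{PROOF}{\ref{sep}}
Let $P=\{(i,A):i<\lambda,\ A\in\mathcal A_i\}$, with $\mathcal A_i$ from \ref{ad}. By recursion on $\nu$ we choose $z_\nu$ and finite sets $e_{\nu,\gamma}\subseteq P$ for $\gamma<\lambda$.

At stage $\nu$, the set $E_\nu=\bigcup\{e_{\nu',\gamma}:\nu'<\nu,\ \gamma<\lambda\}$ has size less than $\gc$. Let $\mathcal J_\nu$ be the ideal generated by the finite sets and the sets $A$ with $(i,A)\in P\setminus E_\nu$ for some $i$. By \ref{ad} it is groupwise dense. By \ref{ideals}(2),(3) there is an infinite $z_\nu$ with $N_{h_\gamma}(z_\nu)\in\mathcal J_\nu$ for all $\gamma<\lambda$. Choose finite $e_{\nu,\gamma}\subseteq P\setminus E_\nu$ such that
\[
N_{h_\gamma}(z_\nu)\subseteq^*\bigcup\{A:(i,A)\in e_{\nu,\gamma}\}.
\]

Let $\gamma$ and $W$ be given. For $\lambda^+$ many $\nu\in W$, the set of first coordinates of $e_{\nu,\gamma}$ is the same finite set $I\subseteq\lambda$. Let $w$ consist of $|I|+1$ such ordinals. The sets $e_{\nu,\gamma}$ for $\nu\in w$ are pairwise disjoint.

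Let $t$ be a large enough member of $\bigcap_{\nu\in w}N_{h_\gamma}(z_\nu)$. For each $\nu\in w$ there is $(i,A)\in e_{\nu,\gamma}$ with $t\in A$, and two members of $w$ have the same $i$. So $t$ lies in the intersection of two distinct members of one $\mathcal A_i$, both taken from a fixed finite list. There are only finitely many such $t$.
\end{PROOF}

\section{Proof of Theorem \ref{main}}

\begin{choice}\label{choice}
Assume $\gr<\gf$, and let $\lambda=\gr$. By \ref{known}(1),(2) we have $\gb\le\gr<\gf\le\gb^+$. So $\lambda=\gb$, and $\lambda$ is regular.

\noindent
1) If $\lambda>\aleph_1$ and there is a $\lambda$-oracle, let $\cC$ be one. Otherwise let $\cC=\emptyset$.

\noindent
2) By \ref{scale}(1), fix a reaping scale $\bar h$ closed for $\cC$.

\noindent
3) Fix $\langle z_\nu:\nu<\gc\rangle$ as in \ref{sep}.
\end{choice}

\begin{claim}\label{cont}
$\gc=\lambda^+$.
\end{claim}

\begin{PROOF}{\ref{cont}}
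For $u,v\in\sF$ write $u\preceq v$ if $u\le^*v\circ h_\gamma$ for some $\gamma$. Any two members of $\sF$ are comparable. Indeed, let $A=\{t:u(t)\le v(t)\}$. If $N_{h_\gamma}(A)$ is cofinite, then for almost all $t$ there is $t'\in A\cap(t,h_\gamma(t)]$, and $u(t)\le u(t')\le v(t')\le v(h_\gamma(t))$. If $N_{h_\gamma}(\omega\setminus A)$ is cofinite, then $v\preceq u$ in the same way.

Write $u_\nu=\nx_{z_\nu}$. For each $v\in\sF$, at most $\lambda$ ordinals $\nu$ satisfy $u_\nu\preceq v$. Otherwise $\lambda^+$ many satisfy $u_\nu\le^*v\circ h_\gamma$ for one $\gamma$. By \ref{scale}(2), some $h_{\gamma'}$ is at least $v\circ h_\gamma$ on an infinite set. That set is almost contained in $N_{h_{\gamma'}}(z_\nu)$ for all these $\nu$, contradicting \ref{sep}.

If $\gc>\lambda^+$, there is therefore $\nu'<\gc$ such that $u_{\nu'}\not\preceq u_\nu$ for all $\nu<\lambda^+$. Then $u_\nu\preceq u_{\nu'}$ for all $\nu<\lambda^+$, which we have just excluded.
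\end{PROOF}

\begin{definition}
For $\nu<\lambda^+$ we define a stack $\mathbf g^\nu$ by recursion on $\beta<\omega_1$. Suppressing $\nu$, let
\[
g^0_\beta(t)=\max\bigl(\{t+1\}\cup\{g^2_\alpha(t):\alpha<\beta,\ \rho(\alpha,\beta)\le t\}\bigr).
\]
For $\ell<2$, let $g^{\ell+1}_\beta$ be a function $g'$ given by \ref{step} for $z=z_\nu$ and $g=g^\ell_\beta$.
\end{definition}

The next claim says that finitely many of these stacks together are wide at all late times. It does not use the oracle.

\begin{claim}\label{twin}
Assume $\lambda>\aleph_1$, and let $h^\nu$ be tame for $\nu<\lambda^+$. Then there are a finite $w\subseteq\lambda^+$ and $n\colon\omega_1\to\omega$ with the following property. Whenever $\beta<\omega_1$ and $t\ge n(\beta)$, there is $\nu\in w$ such that $\beta$ is $h^\nu$-wide at $t$ in $\mathbf g^\nu$.
\end{claim}

\begin{PROOF}{\ref{twin}}
Fix $\nu$. For each $\beta$, two applications of \ref{step} give a tame $f_\beta$ such that $\beta$ is $h^\nu$-wide in $\mathbf g^\nu$ at almost all $t\notin N_{f_\beta}(z_\nu)$. As $\lambda>\aleph_1$, there is $\gamma(\nu)<\lambda$ with $f_\beta\le^*h_{\gamma(\nu)}$ for all $\beta<\omega_1$. So there is $n^\nu\colon\omega_1\to\omega$ such that
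\[
t\ge n^\nu(\beta)\ \text{ and }\ t\notin N_{h_{\gamma(\nu)}}(z_\nu)\quad\Longrightarrow\quad\text{$\beta$ is $h^\nu$-wide at $t$ in $\mathbf g^\nu$.}
\]

Choose $\gamma$ such that $W=\{\nu<\lambda^+:\gamma(\nu)=\gamma\}$ has size $\lambda^+$. By \ref{sep} there are a finite nonempty $w\subseteq W$ and $m<\omega$ with $\bigcap_{\nu\in w}N_{h_\gamma}(z_\nu)\subseteq[0,m)$. Let $n(\beta)$ be the maximum of $m$ and the numbers $n^\nu(\beta)$ for $\nu\in w$.
\end{PROOF}

\begin{proof}[Proof of Theorem \ref{main}]
\renewcommand{\qedsymbol}{$\square_{\text{\ref{main}}}$}
Clause (a) holds by \ref{choice} and \ref{cont}.

For clause (b), suppose that $\lambda>\aleph_1$ and that a $\lambda$-oracle exists. Then $\cC$ is one. For each $\nu<\lambda^+$, Theorem \ref{oracle} gives a tame $h^\nu$ and $\tau^\nu\colon\omega_1\to\omega$ such that $X_{\mathbf g^\nu}(\eta,h^\nu,\tau^\nu)$ is finite for every $\eta<\omega_1$.

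Take $w$ and $n$ from \ref{twin}. Increasing $n$, we may assume $n(\beta)\ge\tau^\nu(\beta)$ for all $\nu\in w$ and all $\beta$. Choose $m$ such that $Y=\{\beta<\omega_1:n(\beta)=m\}$ is uncountable, and choose $\eta<\omega_1$ such that $Y\cap\eta$ is infinite.

By \ref{rho}(a), almost all $\beta\in Y\cap\eta$ satisfy $\rho(\beta,\eta)\ge m$. By the choice of $w$ and $n$, every such $\beta$ belongs to
\[
\bigcup_{\nu\in w}X_{\mathbf g^\nu}(\eta,h^\nu,\tau^\nu).
\]
This set is finite, a contradiction.

Clause (c) follows from (a), (b) and \ref{exist}.
\end{proof}

\section{Applications to the remaining case}

We first answer Problem \ref{prob}(B).

\begin{corollary}\label{ccc}
1) Let $\lambda>\aleph_1$ be regular with $\lambda^{\aleph_1}=\lambda$, and let $\mathbb P$ be a $\lambda$-c.c.\ forcing which preserves $\aleph_1$. Then $\mathbb P$ forces that if $\gc=\lambda^+$, then $\gf\le\gr$ and FD fails.

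\noindent
2) In a c.c.c.\ extension of a model of $2^{\aleph_1}=\aleph_2$, FD implies $\gr=\aleph_1$ and $\gc=\aleph_2$.

\noindent
3) Let $\lambda=\lambda^{<\lambda}>\aleph_1$. Force as in \cite{Sh895}, first without adding $\lambda$-sequences of ordinals and then by a c.c.c.\ forcing. If $\gc=\lambda^+$ in the extension, then FD fails there.
\end{corollary}

\begin{PROOF}{\ref{ccc}}
1) By \ref{easy} there is a $\lambda$-oracle in the extension. If $\gr<\gf$ and $\gc=\lambda^+$ there, then $\gr=\lambda$ by \ref{main}(a). This contradicts \ref{main}(b). For FD use \ref{known}(1),(3).

\noindent
2) Use \ref{main}, and part (1) with $\lambda=\aleph_2$.

\noindent
3) After the first step $\lambda$ is still regular and $\lambda^{\aleph_1}=\lambda$. So part (1) applies to the second step.
\end{PROOF}

For sets of order type $\omega$ no oracle is needed. This gives a second restriction on a positive answer to Question \ref{open}.

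\begin{claim}\label{ladder}
Assume $\aleph_1<\gr<\gf$. Let $\mathcal L$ be a family of $\aleph_1$ subsets of $\omega_1$, each of order type $\omega$. Then some $n\colon\omega_1\to\omega$ is finite-to-one on every $L\in\mathcal L$. In particular $\clubsuit$ fails.
\end{claim}

\begin{PROOF}{\ref{ladder}}
We use the objects of \S4. For $L\in\mathcal L$ choose a strictly increasing sequence $\langle t^L_\beta:\beta\in L\rangle$ in $\omega$ with $t^L_\beta\ge\rho(\alpha,\beta)$ for all $\alpha\in L\cap\beta$.

Let $\nu<\lambda^+$. By \ref{two}, \ref{mono} and $\aleph_1<\lambda$, there is a tame $h^\nu$ such that for every $L\in\mathcal L$, only finitely many $\beta\in L$ are $h^\nu$-wide at $t^L_\beta$ in $\mathbf g^\nu$. Take $w$ and $n$ from \ref{twin}. For each $L$ we then have $n(\beta)>t^L_\beta$ for almost all $\beta\in L$. So $n$ is finite-to-one on $L$.

An uncountable set on which $n$ is constant includes no member of $\mathcal L$. Hence there is no $\clubsuit$-sequence.
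\end{PROOF}

\begin{remark}
Question \ref{open} cannot be settled just by extending Claim \ref{exist} to $\aleph_2$. Suppose $\cC$ is an $\aleph_2$-oracle, and list the ranges of the proper initial segments of its members as $\langle a_\beta:\beta<\omega_2\rangle$. Given a club $E$, let $F(s)$ be a member of $E$ above the range of $s$, and above the least index of that range if it is listed. If $c\in\cC$ works for $F$, then its supremum $\delta$ lies in $E$, and the range of $c$ is a set $A_\delta$ as in \ref{app}. So the conclusion of \ref{app} holds for $\aleph_2$. That conclusion fails in a model which Mitchell \cite{Mit} obtained from a large cardinal.
\end{remark}

\end{document}
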